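\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\He}{\mathbb H}
\newcommand{\G}{\mathbb G}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\eg}{\nabla_\eps}
\newcommand{\hg}{\nabla_0}

\begin{document}

\title[The $p$-Laplace system in the Heisenberg group]{Everywhere regularity for the $p$-Laplace system\\ in the first Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study vector-valued weak solutions of the horizontal $p$-Laplace system. In the first Heisenberg group $\He^1$ we show that their horizontal gradient is locally bounded and H\"older continuous, for every $1<p<\infty$ and any number of components. This is the analogue of Uhlenbeck's theorem, and it extends to all three-dimensional contact sub-Riemannian manifolds. In a step two Carnot group of homogeneous dimension $Q$, and in particular in $\He^n$, we reach the same conclusion when $|p-2|/p<2\sqrt{Q-3}/(Q-2)$. Following a scheme used by Pisante and Vecchi for scalar capacitary potentials, we first estimate the vertical derivatives and then insert them in a Bochner identity, uniformly along the Riemannian approximation.
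\end{abstract}
\maketitle

\section{Introduction}

Let $\G$ be a Carnot group of step two, with horizontal vector fields $X_1,\dots,X_m$ and homogeneous dimension $Q$. The model case is the Heisenberg group $\He^n$, where $m=2n$ and $Q=2n+2$. Let $\Omega\subset\G$ be open, $1<p<\infty$ and $N\ge1$. This paper concerns maps $u:\Omega\to\R^N$ solving the $p$-Laplace system
\begin{equation}\label{system}
\sum_{i=1}^m X_i\big(|\hg u|^{p-2}X_iu\big)=0\qquad\text{in }\Omega .
\end{equation}
Here $\hg u=(X_1u,\dots,X_mu)$ is an $N\times m$ matrix and $|\cdot|$ is the Frobenius norm, so that all the components of $u$ are coupled. Solutions are understood as follows.

\begin{definition}
A map $u$ in the horizontal Sobolev space $HW^{1,p}_{loc}(\Omega;\R^N)$ is a weak solution of \eqref{system} if
$\int_\Omega|\hg u|^{p-2}\hg u:\hg\varphi=0$ for every $\varphi\in C_c^\infty(\Omega;\R^N)$. Equivalently, $u$ is a local minimizer of $\int|\hg u|^p$.
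\end{definition}

In Euclidean space, solutions of \eqref{system} have H\"older continuous gradient. This was proved by Uhlenbeck \cite{Uh} for $p\ge2$ and extended to all $p>1$ in \cite{To,AF,Ha}. The theorem depends on the special form of the system, which makes the energy density a subsolution of a scalar equation.

In $\He^n$ the corresponding statement is known for a single equation, $N=1$. After results for restricted ranges of $p$, among them \cite{DM,MZZ}, it was obtained by Zhong \cite{Zh} and by Mukherjee and Zhong \cite{MZ}. Citti and Mukherjee \cite{CiMu} then treated general vector fields of step two. For systems, the results we are aware of give partial regularity, that is, regularity outside a closed null set; see Capogna and Garofalo \cite{CG} and F\"oglein \cite{Fo}. The $C^{1,\alpha}$ regularity of solutions of \eqref{system} in the Heisenberg group is item (ii) in the list of open problems of Capogna, Citti and Zhong \cite{CCZ}.

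Our main result answers this question in the first Heisenberg group, for all exponents.

\begin{theorem}\label{thm:H1}
Let $\G=\He^1$, $1<p<\infty$ and $N\ge1$. There exist $\alpha\in(0,1)$ and $C>0$, depending only on $p$ and $N$, such that every weak solution $u$ of \eqref{system} satisfies $\hg u\in C^{0,\alpha}_{loc}(\Omega)$ and
\begin{equation}\label{main-est}
\sup_{B_{r/2}(g)}|\hg u|+r^\alpha[\hg u]_{\alpha;B_{r/2}(g)}\le C\Big(\fint_{B_r(g)}|\hg u|^p\Big)^{1/p}
\qquad\text{whenever }B_r(g)\subset\Omega .
\end{equation}
\end{theorem}

Balls and H\"older seminorms refer to a fixed homogeneous distance, equivalent to the Carnot--Carath\'eodory one. In higher dimension we obtain the same conclusion in an explicit range of exponents.

\begin{theorem}\label{thm:step2}
Let $\G$ be a Carnot group of step two, let $N\ge1$, and assume that
\begin{equation}\label{range}
\Big(\frac{p-2}{p}\Big)^2+\Big(\frac{Q-4}{Q-2}\Big)^2<1 .
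\end{equation}
Then every weak solution of \eqref{system} satisfies \eqref{main-est}, with $\alpha\in(0,1)$ and $C$ depending only on $\G$, $p$ and $N$.
\end{theorem}

In $\He^n$ condition \eqref{range} reads $|p-2|/p<\sqrt{2n-1}/n$. It holds for all $p>1$ when $n=1$, so Theorem \ref{thm:H1} is a special case of Theorem \ref{thm:step2}. For $n=2$ it gives $8-4\sqrt3<p<8+4\sqrt3$, roughly $1.08\le p\le14.9$, an interval containing the conformal exponent $p=6$. It contains $[2,4]$ as long as $n\le7$.

Letting $r\to\infty$ in \eqref{main-est} we get a Liouville theorem: under \eqref{range}, an entire solution with bounded horizontal gradient is an affine function of the horizontal coordinates. A freezing argument gives the following extension.

\begin{corollary}\label{cor:contact}
Let $M$ be a contact manifold of dimension $2n+1$, with a smooth sub-Riemannian metric and a smooth volume. Let $1<p<\infty$ if $n=1$, and $|p-2|/p<\sqrt{2n-1}/n$ if $n\ge2$. Then the horizontal differential is locally H\"older continuous for
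\begin{enumerate}
\item every local minimizer $u:M\to\R^N$ of the horizontal $p$-energy;
\item every locally H\"older continuous local minimizer of the horizontal $p$-energy among maps into a smooth closed Riemannian manifold.
\end{enumerate}
In {\rm(2)} the continuity assumption is automatic if $p>2n+2$.
\end{corollary}

The strategy comes from the work of Pisante and Vecchi \cite{PV} on the inverse mean curvature flow. They bound the gradient of scalar $p$-capacitary potentials uniformly along the Riemannian approximation of $\He^n$, although the Ricci curvature of the approximating metrics has no uniform lower bound. They first control the vertical derivative $Tu$, which solves the linearized equation. They then write a Bochner identity in terms of the rough Hessian, in which the curvature cancels and only a pairing between $\eg Tu$ and the rotated horizontal gradient remains. We show that this identity has a counterpart for systems which retains Uhlenbeck's scalar structure (Proposition \ref{prop:bochner}).

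The first step, on the other hand, has to be changed. For $N\ge2$ the map $Tu$ solves a linear system whose coefficients are a rank one perturbation of the identity, multiplied by a scalar weight. This is the form of De Giorgi's counterexample \cite{DG}, and no maximum principle is available. For the same reason one loses the Caccioppoli inequalities for arbitrarily high powers of $Tu$, on which \cite{Zh,MZ} rest.

We use instead that only one finite power is needed. The Caccioppoli inequality with weight $|Tu|^\beta$ survives when $\beta\ge0$ satisfies an angle condition, and for every $p$ this condition allows some $\beta>0$. Testing the Bochner identity with a power of $|Tu|$, a device due to Zhong \cite{Zh}, we deduce a weighted $L^{\beta+4}$ bound for $Tu$ in terms of the supremum of the gradient. If $\beta+4>Q$, the vertical term in the Bochner identity is subcritical and De Giorgi's iteration closes the gradient estimate. In $\He^1$ any $\beta>0$ is enough. The same bound shows that at small scales $\hg u$ is almost constant along the centre, with a power rate. H\"older continuity then follows by comparison with solutions of the Euclidean system.

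We do not settle the problem in $\He^n$, $n\ge2$, for exponents violating \eqref{range}, and we do not claim that \eqref{range} is sharp. It enters the proof only through Proposition \ref{prop:vertical}.

The paper is organized as follows. Section 2 fixes the notation and introduces the regularized systems. Section 3 contains the Caccioppoli inequality for the vertical derivatives. In Section 4 we prove the Bochner identity and the weighted integrability of $Tu$, and in Section 5 the uniform gradient bound. Section 6 is devoted to the comparison with the Euclidean system. The main results are proved in Section 7.

\section{Notation and preliminary results}

We refer to \cite{BLU} for background on Carnot groups. In exponential coordinates $\G=\R^m\times\R^k$, with points $g=(z,t)$ and product
\[
(z,t)(z',t')=(z+z',t+t'+b(z,z')),
\]
where $b$ is bilinear and skew-symmetric and its values span $\R^k$. The dilations are $(z,t)\mapsto(rz,r^2t)$, and $Q=m+2k\ge4$. The left invariant vector fields
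\[
X_i=\partial_{z_i}+\sum_{l=1}^kb_l(z,e_i)\partial_{t_l},\qquad T_l=\partial_{t_l}
\]
are divergence free. Each $T_l$ is central and is a linear combination of the commutators $[X_i,X_j]$. Integrals are taken with respect to Lebesgue measure.

We fix a symmetric, subadditive homogeneous norm $\|\cdot\|$ which is smooth away from the origin \cite{HS}. The balls of the distance $\|g^{-1}g'\|$ are denoted by $B_r(g)$, and $B_r=B_r(0)$. For $\tau\in\R^k$ we write $\|\tau\|=\|(0,\tau)\|$, which is comparable to $|\tau|^{1/2}$, and
\[
u_\tau(z,t)=u(z,t+\tau).
\]
System \eqref{system} is invariant under left translations, dilations and multiplication of $u$ by constants. In particular $u_\tau$ is a solution if $u$ is. Unless otherwise stated, $c$ and $C$ denote positive constants depending only on $\G$, $p$, $N$ and the exponents $\beta$, $q$ introduced below.

We use the Sobolev inequality \cite{Fol}
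\begin{equation}\label{sobolev}
\|\psi\|_{L^{2Q/(Q-2)}}\le C\|\hg\psi\|_{L^2}
\end{equation}
for compactly supported Lipschitz functions $\psi$, and the fact that maps with bounded horizontal gradient are locally Lipschitz for the distance above. We also use Campanato's criterion: if $\inf_\xi\fint_{B_\rho(g)}|f-\xi|\le C\rho^\alpha$ for all small $\rho$, uniformly in the centre $g$, then $f$ has an $\alpha$-H\"older representative, with a corresponding estimate.

Set $\A(\xi)=|\xi|^{p-2}\xi$, $p'=p/(p-1)$, $\bar p=\max\{2,p\}$ and $\mathcal D(\xi,\zeta)=(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|^2$. The following inequalities are standard:
\begin{gather}
(\A(\xi)-\A(\zeta)):(\xi-\zeta)\ge c\,\mathcal D(\xi,\zeta),\qquad
|\xi|^p-|\zeta|^p-p\A(\zeta):(\xi-\zeta)\ge c\,\mathcal D(\xi,\zeta),\label{mono}\\
|\A(\xi)-\A(\zeta)|^{p'}\le C(L,p)|\xi-\zeta|\qquad\text{if }|\xi|,|\zeta|\le L.\label{cont}
\end{gather}
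If $\xi,\zeta$ are functions on a probability space, H\"older's inequality gives
\begin{equation}\label{holder}
\|\xi-\zeta\|_{L^p}\le C\,\|\mathcal D(\xi,\zeta)\|_{L^1}^{1/\bar p}\big(\|\xi\|_{L^p}+\|\zeta\|_{L^p}\big)^{1-p/\bar p}.
\end{equation}

From the classical theory we need two facts, both valid for $1<p<\infty$; see \cite{Uh,To,GM,AF,Ha}. We write $D_r=\{z\in\R^m:|z|<r\}$.
\begin{itemize}
\item[(U1)] On a smooth Riemannian manifold, $\R^N$-valued local minimizers of $\int(\mu^2+|du|^2)^{p/2}$ with $\mu>0$ are of class $C^{1,\gamma}_{loc}$ for some $\gamma>0$. Hence they are smooth, by Schauder theory.
\item[(U2)] There are $\alpha_0>0$ and $C$, depending on $m,N,p$, such that every weak solution $h\in W^{1,p}(D_r;\R^N)$ of $\operatorname{div}\A(\nabla h)=0$ satisfies
\[
\sup_{D_\rho}|\nabla h-\nabla h(0)|\le C\Big(\frac\rho r\Big)^{\alpha_0}\Big(\fint_{D_r}|\nabla h|^p\Big)^{1/p}\qquad\text{for }\rho\le r/2 .
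\]
\end{itemize}

We now introduce the Riemannian approximation. For $\eps\in(0,1]$ let
\[
(E_1,\dots,E_{m+k})=(X_1,\dots,X_m,\eps T_1,\dots,\eps T_k),\qquad \eg u=(E_1u,\dots,E_{m+k}u).
\]
Repeated indices are summed. We have $[E_i,E_j]=c_{ij}^lT_l$, where the constants $c^l_{ij}=-c^l_{ji}$ do not depend on $\eps$. For $\mu>0$ the regularized system is
\begin{equation}\label{reg}
E_iA_i=0,\qquad\text{where}\quad A_i=wE_iu,\quad w=S^{p-2},\quad S=(\mu^2+|\eg u|^2)^{1/2}.
\end{equation}
Its weak solutions are smooth by (U1), applied to the metric for which the frame $(E_i)$ is orthonormal. If $u$ solves \eqref{reg} and $F>0$, then $u/F$ solves \eqref{reg} with $\mu/F$ in place of $\mu$. \emph{No constant below depends on $\eps$ or $\mu$.}

For a solution of \eqref{reg} we set
\[
v_l=T_lu,\qquad v=(v_1,\dots,v_k),\qquad H=(E_jE_iu)_{i,j},\qquad \nu=\eg u/S .
\]
Since $|\nu|<1$ and each $T_l$ is a combination of commutators,
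\begin{equation}\label{vH}
|\eg S|\le|H|,\qquad |v|\le C|H| .
\end{equation}
For any vector field $Y$ the matrix $A=(A_i)$ satisfies
\begin{equation}\label{linearized}
YA=w\,\M(Y\eg u),\qquad \M\xi=\xi+(p-2)(\nu:\xi)\nu .
\end{equation}
The operator $\M$ is symmetric, and its eigenvalues lie between $1$ and $p-1$.

For $\frac12\le r<R\le1$ there is a cut-off function $\eta\in C_c^\infty(B_R)$ with $0\le\eta\le1$, $\eta=1$ on $B_r$ and $|\eg\eta|\le C/(R-r)$. By translation and dilation, when $\eps\le R$ there is also a cut-off between $B_{R}(g)$ and $B_{2R}(g)$ with $|\eg\eta|\le C/R$.

\begin{lemma}\label{lem:approx}
Let $u$ be a weak solution of \eqref{system} in a neighbourhood of $\overline{B_1}$. There are $\eps_j\to0$ and solutions $u^j$ of \eqref{reg} in $B_1$, with $\eps=\mu=\eps_j$, such that $u^j\rightharpoonup u$ in $HW^{1,p}(B_1)$ and the corresponding densities satisfy
$\limsup_j\int_{B_1}S_j^p\le\int_{B_1}|\hg u|^p$.
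\end{lemma}

\begin{proof}
Group convolution gives maps $\phi^j$, smooth near $\overline{B_1}$, which converge to $u$ in $HW^{1,p}(B_1)$. Choose $\eps_j\to0$ with $\eps_j\sup_{B_1}|T_l\phi^j|\to0$ for all $l$. Let $u^j$ minimize $\int_{B_1}(\eps_j^2+|\nabla_{\eps_j}\cdot|^2)^{p/2}$ in $\phi^j+W_0^{1,p}(B_1)$. Comparison with $\phi^j$ gives the energy bound.

Consequently $u^j-\phi^j$ is bounded in $HW_0^{1,p}(B_1)$. Any weak limit point of $(u^j)$ belongs to $u+HW^{1,p}_0(B_1)$, and its energy does not exceed that of $u$. By strict convexity it equals $u$.
\end{proof}

\section{A Caccioppoli inequality for the vertical derivatives}

In this section we determine which powers of $|v|$ can be used to test the linearized system. The algebraic condition that we find is known from the work of Cialdea and Maz'ya \cite{CM} on the $L^q$-dissipativity of linear systems. We include a short proof of what is needed.

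\begin{lemma}\label{lem:angle}
Let $p>1$ and $\beta\ge0$ satisfy
\begin{equation}\label{beta}
\Big(\frac{p-2}p\Big)^2+\Big(\frac\beta{\beta+2}\Big)^2<1 .
\end{equation}
Let $M_1,M_2$ be symmetric operators on a Euclidean space. Assume that the eigenvalues of $M_1$ lie between $1$ and $p-1$, and those of $M_2$ between $1$ and $1+\beta$. Then $\langle M_1\xi,M_2\xi\rangle\ge c(p,\beta)|\xi|^2$ for all $\xi$, with $c(p,\beta)>0$.
\end{lemma}

\begin{proof}
If a symmetric operator $M$ has eigenvalues in $[a,a']\subset(0,\infty)$, then
\[
\Big|\frac2{a+a'}M\xi-\xi\Big|\le\frac{a'-a}{a'+a}|\xi| .
\]
Hence the angle between $\xi$ and $M\xi$ is at most $\arcsin\frac{a'-a}{a'+a}$. The angle between $M_1\xi$ and $M_2\xi$ is therefore at most
\[
\arcsin\frac{|p-2|}p+\arcsin\frac\beta{\beta+2},
\]
which is smaller than $\pi/2$ by \eqref{beta}. Since $|M_1\xi|\ge\min\{1,p-1\}|\xi|$ and $|M_2\xi|\ge|\xi|$, the claim follows.
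\end{proof}

\begin{proposition}\label{prop:vertical}
Let $u$ solve \eqref{reg} in $B_1$ and let $\beta\ge0$ satisfy \eqref{beta}. For every Lipschitz function $\eta$ with compact support in $B_1$,
\begin{equation}\label{vertical}
\int\eta^2w|v|^\beta|\eg v|^2\le C\int w|v|^{\beta+2}|\eg\eta|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Each $T_l$ commutes with the frame. Differentiating \eqref{reg} and using \eqref{linearized}, we get
\[
E_i\big(w\,\M\eg v_l\big)_i=0,\qquad l=1,\dots,k .
\]
Let $\sigma>0$ and $|v|_\sigma=(\sigma+|v|^2)^{1/2}$. We test the $l$-th system with $\eta^2|v|_\sigma^\beta v_l$ and sum over $l$. Note that
\[
E_i\big(|v|_\sigma^\beta v\big)=|v|_\sigma^\beta\Big(E_iv+\beta\,\frac{v\cdot E_iv}{|v|_\sigma^2}\,v\Big).
\]
Thus $\eg(|v|^\beta_\sigma v)=|v|_\sigma^\beta M_2\eg v$, where $M_2$ is symmetric with eigenvalues in $[1,1+\beta]$. Let $M_1$ act as $\M$ on each block $\eg v_l$. Lemma \ref{lem:angle} gives
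\[
c\int\eta^2w|v|_\sigma^\beta|\eg v|^2\le\int\eta^2w|v|_\sigma^\beta\langle M_1\eg v,M_2\eg v\rangle\le C\int|\eta|\,|\eg\eta|\,w|v|_\sigma^\beta|v|\,|\eg v| .
\]
We apply Young's inequality and let $\sigma\to0$.
\end{proof}

Condition \eqref{beta} always holds for $\beta=0$, and it is open in $\beta$. Assumption \eqref{range} says that it holds for $\beta=Q-4$. \emph{From now on we assume \eqref{range}, and we fix an exponent}
\begin{equation}\label{q}
q>Q\quad\text{such that \eqref{beta} holds with }\beta=q-4 .
\end{equation}

\section{Pointwise Bochner identity for the energy density}

We next derive a scalar equation for $S$. When $\G=\He^n$ and $N=1$ it is a form of the identity for the rough Hessian in \cite[Section 6]{PV}. When all the constants $c^l_{ij}$ vanish it is Uhlenbeck's identity. Define the symmetric matrix
\[
a_{ij}=\delta_{ij}+(p-2)\frac{E_iu\cdot E_ju}{S^2},
\]
whose eigenvalues lie between $1$ and $p-1$.

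\begin{proposition}\label{prop:bochner}
Every solution of \eqref{reg} satisfies
\begin{equation}\label{bochner}
E_i\big(wS\,a_{ij}E_jS\big)=E_jA_i\cdot E_jE_iu-2c_{ij}^l\,A_i\cdot E_jv_l ,
\end{equation}
and $E_jA_i\cdot E_jE_iu\ge\min\{1,p-1\}\,w|H|^2$.
\end{proposition}

\begin{proof}
The lower bound follows from \eqref{linearized} with $Y=E_j$. To prove the identity, we compute the divergence of $W_i=E_jA_i\cdot E_ju$ in two ways.

Since $E_iA_i=0$, we have $E_iE_jA_i=c_{ij}^lT_lA_i$, with summation over $i$. Also $E_iE_ju=E_jE_iu+c_{ij}^lv_l$. Hence
\[
E_iW_i=c_{ij}^l\,T_lA_i\cdot E_ju+E_jA_i\cdot E_jE_iu+c_{ij}^l\,E_jA_i\cdot v_l .
\]
The matrix $A_i\cdot E_ju=wE_iu\cdot E_ju$ is symmetric, so $c_{ij}^lA_i\cdot E_ju=0$ for each $l$. Applying $T_l$ and summing over $l$ gives $c_{ij}^lT_lA_i\cdot E_ju=-c_{ij}^lA_i\cdot E_jv_l$. Therefore
\begin{equation}\label{div1}
E_iW_i=E_jA_i\cdot E_jE_iu+c_{ij}^l\big(E_jA_i\cdot v_l-A_i\cdot E_jv_l\big).
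\end{equation}

On the other hand, $E_iE_ju\cdot E_ju=SE_iS$ and $E_jw=(p-2)wE_jS/S$. Thus
\[
W_i=wE_jE_iu\cdot E_ju+(E_jw)\,E_iu\cdot E_ju=wS\,a_{ij}E_jS+c_{ji}^l\,A_j\cdot v_l .
\]
Taking the divergence, and exchanging the names of $i$ and $j$ in the last term, we find
\begin{equation}\label{div2}
E_iW_i=E_i\big(wS\,a_{ij}E_jS\big)+c_{ij}^l\big(E_jA_i\cdot v_l+A_i\cdot E_jv_l\big).
\end{equation}
Comparing \eqref{div1} and \eqref{div2} proves \eqref{bochner}.
\end{proof}

The last term in \eqref{bochner} can be estimated either directly or after one integration by parts. We shall need both versions.

\begin{corollary}
Let $u$ solve \eqref{reg} in $B_1$, and let $\varphi\ge0$ be Lipschitz with compact support in $B_1$. Then
\begin{align}
\int\varphi\,w|H|^2&\le C\int wS\big(|H|\,|\eg\varphi|+\varphi|\eg v|\big),\label{weakA}\\
c\int\varphi\,w|H|^2+\int wS\,a_{ij}E_jS\,E_i\varphi&\le C\int w|v|\big(\varphi|H|+S|\eg\varphi|\big).\label{weakB}
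\end{align}
\end{corollary}

\begin{proof}
Multiplying \eqref{bochner} by $\varphi$ and integrating, we get
\[
c\int\varphi\,w|H|^2+\int wS\,a_{ij}E_jS\,E_i\varphi\le2c_{ij}^l\int\varphi\,A_i\cdot E_jv_l=-2c_{ij}^l\int E_j(\varphi A_i)\cdot v_l .
\]
We have $|A|\le wS$, $|\eg A|\le Cw|H|$ and $|\eg S|\le|H|$. The first expression for the right hand side gives \eqref{weakA}, and the second gives \eqref{weakB}.
\end{proof}

Combining \eqref{weakA} with Proposition \ref{prop:vertical} we obtain the integrability of the vertical derivatives. The exponent exceeds the one in \eqref{vertical} by two, and this is what makes the case $Q=4$ accessible for every $p$.

\begin{proposition}\label{prop:Lq}
Let $u$ solve \eqref{reg} in $B_1$ and let $\eta\in C_c^\infty(B_1)$ be nonnegative. Set
\[
K=\sup|\eg\eta|,\qquad F=\sup_{\operatorname{spt}\eta}S,\qquad \mathcal E=\int_{\operatorname{spt}\eta}S^p .
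\]
Then
\begin{equation}\label{Lq}
\int\eta^q\,w|v|^q\le CK^qF^{q-2}\mathcal E .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $J_0=\int\eta^2w|H|^2$. We use \eqref{weakA} with $\varphi=\eta^2$. Since $wS=w^{1/2}S^{p/2}$, the Cauchy--Schwarz inequality gives
\[
J_0\le CK\mathcal E^{1/2}J_0^{1/2}+C\mathcal E^{1/2}\Big(\int\eta^4w|\eg v|^2\Big)^{1/2}.
\]
By \eqref{vertical} with $\beta=0$ and cut-off $\eta^2$, and by \eqref{vH}, the last integral is at most $CK^2J_0$. Thus $J_0\le CK^2\mathcal E$, and in particular
\begin{equation}\label{L2}
\int\eta^2w|v|^2\le CK^2\mathcal E .
\end{equation}

\emph{Step 2.} Let $\varphi=\eta^q|v|^{q-2}$, which is of class $C^1$ because $q>4$, and let $J=\int\varphi\,w|H|^2$. We have
\[
|\eg\varphi|\le C\eta^q|v|^{q-3}|\eg v|+CK\eta^{q-1}|v|^{q-2},
\]
while \eqref{vH} gives $\varphi|\eg v|\le C\eta^q|v|^{q-3}|H|\,|\eg v|$. Hence \eqref{weakA} yields
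\begin{align*}
J&\le CF\int w|H|\big(\eta^q|v|^{q-3}|\eg v|+K\eta^{q-1}|v|^{q-2}\big)\\
&\le CFJ^{1/2}\Big(\int\eta^qw|v|^{q-4}|\eg v|^2+K^2\int\eta^{q-2}w|v|^{q-2}\Big)^{1/2}.
\end{align*}
By \eqref{q} we may apply \eqref{vertical} with $\beta=q-4$ and cut-off $\eta^{q/2}$. This bounds the first term in the last bracket by a multiple of the second. Writing $s=\eta|v|$ and using \eqref{vH} once more, we obtain
\[
\int w\,s^q\le CJ\le C_1K^2F^2\int w\,s^{q-2}.
\]

\emph{Step 3.} For every $\lambda>0$ we have $s^{q-2}\le\lambda^{-2}s^q+\lambda^{q-4}s^2$. We choose $\lambda^2=2C_1K^2F^2$ and absorb the first term, which is finite because $u$ is smooth. This gives
\[
\int w\,s^q\le C(KF)^{q-2}\int w\,s^2,
\]
and \eqref{L2} concludes the proof.
\end{proof}

\section{Uniform gradient estimates for the regularized systems}

On the set where $S$ is comparable to its supremum the weight $w$ is harmless, and \eqref{Lq} controls $v$ in $L^q$ with $q>Q$. This is enough for De Giorgi's iteration. We first show that small energy halves the supremum.

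\begin{lemma}\label{lem:half}
There are $c_0,\kappa>0$ with the following property. Let $u$ solve \eqref{reg} in $B_1$ and let $\frac78\le r<R\le\frac{15}{16}$. If $S\le1$ in $B_R$ and $\int_{B_R}S^p\le c_0(R-r)^\kappa$, then $S\le\frac12$ in $B_r$.
\end{lemma}

\begin{proof}
Set $d=R-r$ and, for $j\ge0$,
\[
r_j=r+2^{-j-1}d,\qquad\lambda_j=\tfrac12-2^{-j-2},\qquad U_j=B_{r_j}\cap\{S>\lambda_j\}.
\]
On $U_0$ we have $\frac14\le S\le1$, so $w$ and $S$ are comparable to $1$. Proposition \ref{prop:Lq}, with a cut-off between $B_{r_0}$ and $B_R$, gives
\begin{equation}\label{vU}
\int_{U_0}|v|^q\le Cd^{-q}.
\end{equation}

Let $\eta$ be a cut-off between $B_{r_{j+1}}$ and $B_{r_j}$. We use \eqref{weakB} with $\varphi=\eta^2(S-\lambda_j)_+$. Since $(S-\lambda_j)_+\le1$, we get
\[
\int_{U_j}\big(\varphi|H|^2+\eta^2|\eg S|^2\big)\le C\int_{U_j}\Big(\eta|\eg\eta|\big(|\eg S|+|v|\big)+\varphi|H||v|+\eta^2|v||\eg S|\Big).
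\]
Young's inequality, followed by H\"older's inequality and \eqref{vU}, gives
\[
\int\big|\eg\big(\eta(S-\lambda_j)_+\big)\big|^2\le C\int_{U_j}\big(|\eg\eta|^2+|v|^2\big)\le C4^jd^{-2}|U_j|^{1-2/q}.
\]
On $U_{j+1}$ we have $\eta(S-\lambda_j)_+\ge2^{-j-3}$. As $|\hg\psi|\le|\eg\psi|$, the Sobolev inequality \eqref{sobolev} implies
\[
|U_{j+1}|^{1-2/Q}\le C16^jd^{-2}|U_j|^{1-2/q}.
\]

Define $\theta$ by $1+\theta=(1-2/q)/(1-2/Q)$. Then $\theta>0$, because $q>Q$. By the usual lemma on fast geometric convergence \cite[Lemma 7.1]{Gi}, $|U_j|\to0$ provided that
\[
|U_0|\le c\,d^\kappa,\qquad\kappa=\frac{2Q}{(Q-2)\theta}.
\]
Since $|U_0|\le4^p\int_{B_R}S^p$, this holds if $c_0$ is small.
\end{proof}

\begin{theorem}\label{thm:lip}
Every solution of \eqref{reg} in $B_1$ satisfies
\begin{equation}\label{lip}
\sup_{B_{7/8}}S\le C\Big(\int_{B_1}S^p\Big)^{1/p},\qquad
\int_{B_{3/4}}w|v|^q\le C\Big(\int_{B_1}S^p\Big)^{(p+q-2)/p}.
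\end{equation}
\end{theorem}

\begin{proof}
For $\frac78\le r\le\frac{15}{16}$ let $F(r)=\sup_{B_r}S$. This is finite and positive. Given $r<R$ in this interval, we apply Lemma \ref{lem:half} to $u/F(R)$. Either $F(r)\le\frac12F(R)$, or $c_0(R-r)^\kappa F(R)^p<\int_{B_1}S^p$. In both cases
\[
F(r)\le\tfrac12F(R)+C(R-r)^{-\kappa/p}\Big(\int_{B_1}S^p\Big)^{1/p}.
\]
The iteration lemma \cite[Lemma 6.1]{Gi} gives the first inequality in \eqref{lip}. The second follows from it and from Proposition \ref{prop:Lq}, with a cut-off between $B_{3/4}$ and $B_{7/8}$.
\end{proof}

\section{Comparison with the Euclidean system}

We now return to \eqref{system}. In the first result of this section we pass to the limit in \eqref{lip} and show that $\hg u$ varies slowly along the centre. In the second we deduce H\"older continuity from this property alone.

\begin{proposition}\label{prop:slow}
Let $u$ be a weak solution of \eqref{system} in a neighbourhood of $\overline{B_1}$, with $\fint_{B_1}|\hg u|^p\le1$. Set $\delta=(1-Q/q)/\bar p$. There is $L=L(\G,p,N,q)$ such that $|\hg u|\le L$ a.e.\ in $B_{3/4}$ and
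\begin{equation}\label{slow}
\fint_{B_R(g)}|\hg u_\tau-\hg u|\le LR^\delta\qquad\text{for }g\in B_{1/2},\quad0<R\le\tfrac1{16},\quad\|\tau\|\le R .
\end{equation}
\end{proposition}

\begin{proof}
Let $u^j$ be given by Lemma \ref{lem:approx}. By Theorem \ref{thm:lip}, for large $j$ the corresponding quantities satisfy
\begin{equation}\label{unif}
S\le C\quad\text{in }B_{7/8},\qquad\int_{B_{3/4}}w|v|^q\le C .
\end{equation}
The bound for $\hg u$ follows by weak convergence. Fix $g,R,\tau$ as in \eqref{slow}. Then $B_{4R}(g)\subset B_{3/4}$ and $|\tau|\le CR^2$.

\emph{The case $p\ge2$.} Here $w\le C$ in $B_{3/4}$. Take $j$ so large that $\eps=\eps_j\le R$. By \eqref{vertical} with $\beta=0$, H\"older's inequality and \eqref{unif},
\[
\fint_{B_{2R}(g)}w|\eg v|^2\le\frac C{R^2}\fint_{B_{4R}(g)}w|v|^2\le CR^{-2-2Q/q}.
\]
Let $V=w^{1/2}\eg u^j$. Then $|T_lV|^2\le Cw|\eg v|^2$. Since $p\ge2$, we also have $|\eg u^j_\tau-\eg u^j|^p\le C|V_\tau-V|^2$. Integrating along the segment from $0$ to $\tau$, we obtain
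\[
\fint_{B_R(g)}|\hg u^j_\tau-\hg u^j|^p\le C|\tau|^2\fint_{B_{2R}(g)}w|\eg v|^2\le CR^{2-2Q/q}.
\]
Weak lower semicontinuity gives the same bound for $u$, and \eqref{slow} follows.

\emph{The case $p<2$.} Here $w\ge c$ in $B_{3/4}$. By \eqref{unif}, the maps $T_lu^j$ are bounded in $L^q(B_{3/4})$, so that $\|T_lu\|_{L^q(B_{3/4})}\le C$. Let $\eta$ be a cut-off between $B_R(g)$ and $B_{2R}(g)$. We subtract the systems for $u_\tau$ and $u$ and test with $\eta(u_\tau-u)$. Both gradients are bounded on $B_{2R}(g)$, so \eqref{mono} gives
\[
\fint_{B_R(g)}|\hg u_\tau-\hg u|^2\le\frac CR\fint_{B_{2R}(g)}|u_\tau-u|\le\frac{C|\tau|}R\sum_l\fint_{B_{3R}(g)}|T_lu|\le CR^{1-Q/q}.
\]
Again \eqref{slow} follows.
\end{proof}

\begin{proposition}\label{prop:holder}
Let $u$ be a weak solution of \eqref{system} in $B_{3/4}$. Assume that $|\hg u|\le L$ and that \eqref{slow} holds for some $\delta\in(0,1]$. Then $[\hg u]_{\alpha;B_{1/2}}\le C$, where $\alpha\in(0,1)$ and $C$ depend only on $\G,p,N,\delta$ and $L$.
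\end{proposition}

\begin{proof}
In this proof constants may depend on $\delta$ and $L$. We fix a point of $B_{1/2}$ and move it to the origin by a left translation. This preserves the system and commutes with $u\mapsto u_\tau$. We use the boxes $\Pi_R=D_R\times\{|t|<R^2\}$, which are comparable to the balls $B_R$, and three small radii $\rho<r<R$. The idea is to average $u$ in $t$ over the tall, thin box $D_r\times\{|t|<R^2\}$.

\emph{Step 1: averaging.} Fix a nonnegative $\chi_0\in C_c^\infty(\{|t|<1\})$ with integral one, and set
\[
\chi(t)=R^{-2k}\chi_0(t/R^2),\qquad\overline f(z)=\int f(z,t)\chi(t)\,dt,\qquad G=\overline{\hg u}.
\]
For $(z,t)\in\Pi_R$ we have
\[
|\hg u(z,t)-G(z)|\le CR^{-2k}\int_{|\tau|\le2R^2}|\hg u-\hg u_\tau|(z,t)\,d\tau .
\]
Hence \eqref{slow}, applied with a fixed multiple of $R$, gives
\begin{equation}\label{avg1}
\fint_{\Pi_R}|\hg u-G|\le CR^\delta .
\end{equation}

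By the formula for $X_i$ and an integration by parts in $t$, in the sense of distributions
\[
\partial_{z_i}\bar u=G_i+\sum_lb_l(z,e_i)\int\big(u(z,t)-u(0)\big)\partial_{t_l}\chi(t)\,dt .
\]
Now $|u-u(0)|\le CR$ on $\Pi_R$, and $\int|\partial_{t_l}\chi|\le CR^{-2}$. Therefore
\begin{equation}\label{avg2}
|\nabla\bar u-G|\le C\,\frac rR\qquad\text{in }D_r .
\end{equation}
In particular $|\nabla\bar u|\le C$ in $D_r$.

We choose $r=R^{1+\vartheta}$ with $\vartheta=\delta/(4Q)$. By Jensen's inequality, \eqref{cont}, \eqref{avg1} and \eqref{avg2},
\begin{equation}\label{avg3}
\fint_{D_r}\big|\overline{\A(\hg u)}-\A(\nabla\bar u)\big|^{p'}\le C\fint_{D_r}\int|\hg u-\nabla\bar u|\,\chi\,dt\,dz\le C\Big(\frac Rr\Big)^mR^\delta+C\frac rR\le CR^\vartheta .
\end{equation}

\emph{Step 2: comparison.} Let $h\in\bar u+W_0^{1,p}(D_r;\R^N)$ solve $\operatorname{div}\A(\nabla h)=0$, and let $\phi=\bar u-h$. By minimality and Poincar\'e's inequality,
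\[
\fint_{D_r}\big(|\nabla h|^p+|\nabla\phi|^p+r^{-p}|\phi|^p\big)\le C .
\]
We extend $\phi$ by zero and test \eqref{system} with $\phi(z)\chi(t)$. Since
\[
X_i(\phi\chi)=\chi\,\partial_{z_i}\phi+\sum_lb_l(z,e_i)\,\phi\,\partial_{t_l}\chi
\]
and $\A(\hg u)$ is bounded, we obtain
\[
\Big|\fint_{D_r}\overline{\A(\hg u)}:\nabla\phi\Big|\le C\frac r{R^2}\fint_{D_r}|\phi|\le C\frac{r^2}{R^2}=CR^{2\vartheta}.
\]
Together with \eqref{avg3} and the system for $h$, this gives
\[
\fint_{D_r}\big(\A(\nabla\bar u)-\A(\nabla h)\big):\nabla\phi\le CR^{\vartheta/p'} .
\]
By \eqref{mono} and \eqref{holder} we conclude that
\begin{equation}\label{avg4}
\fint_{D_r}|\nabla\bar u-\nabla h|\le CR^{\vartheta'},\qquad\vartheta'=\frac\vartheta{p'\bar p}\le\vartheta .
\end{equation}

\emph{Step 3: conclusion.} Let $\rho=rR^{\vartheta'/(2m)}$. For small $R$ we have $R^{1+2\vartheta}\le\rho\le r/2$. From \eqref{avg1}, \eqref{avg2}, \eqref{avg4} and (U2) we get
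\begin{align*}
\fint_{\Pi_\rho}|\hg u-\nabla h(0)|&\le C\Big[\Big(\frac R\rho\Big)^QR^\delta+\frac rR+\Big(\frac r\rho\Big)^mR^{\vartheta'}+\Big(\frac\rho r\Big)^{\alpha_0}\Big]\\
&\le C\big[R^{\delta/2}+R^\vartheta+R^{\vartheta'/2}+R^{\alpha_0\vartheta'/(2m)}\big].
\end{align*}
As $\rho$ is a fixed positive power of $R$, the right hand side is at most $C\rho^\alpha$ for some $\alpha\in(0,1)$. This holds for all small $\rho$ and all centres in $B_{1/2}$. Campanato's criterion and the bound $|\hg u|\le L$ finish the proof.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorems \ref{thm:H1} and \ref{thm:step2}]
For $\He^1$ we have $Q=4$, and \eqref{range} holds for every $p>1$. It is therefore enough to prove Theorem \ref{thm:step2}. Fix $q$ as in \eqref{q}.

By exhaustion we may assume $\overline{B_r(g)}\subset\Omega$. After a left translation, a dilation and multiplication of $u$ by a constant, we may also assume that $B_r(g)=B_1$ and $\fint_{B_1}|\hg u|^p=1$, the case of zero energy being trivial. Proposition \ref{prop:slow} bounds $\hg u$ and verifies the assumptions of Proposition \ref{prop:holder}. This gives \eqref{main-est}.
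\end{proof}

\begin{remark}\label{rem:basis}
{\rm The theorem applies to any basis of the first layer. The basis enters the constants only through the numbers $c^l_{ij}$, the constants in \eqref{sobolev} and \eqref{vH}, the bounds for the cut-off functions, and the comparison of $\|\cdot\|$ with the boxes and with the Carnot--Carath\'eodory distance. All these are locally uniform with respect to the basis. Hence \eqref{main-est} holds for local minimizers of $\int|P(\hg u)\sigma|^p$, where $P\in GL(N)$ and $\sigma\in GL(m)$ are constant matrices. The constants then depend also on a bound for $|P^{\pm1}|$ and $|\sigma^{\pm1}|$.}
\end{remark}

For the corollary we need one more auxiliary result. Its proof is the classical freezing argument; compare \cite{GM}.

\begin{lemma}\label{lem:freeze}
Assume \eqref{range}, and let $u\in HW^{1,p}(\Omega;\R^N)$ and $\Lambda,\gamma,r_0>0$. Suppose that for every ball $B=B_r(g)\Subset\Omega$ with $r\le r_0$ there are constant matrices $P,\sigma$, with $|P^{\pm1}|,|\sigma^{\pm1}|\le\Lambda$, such that
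\begin{equation}\label{almost}
\int_B|P(\hg u)\sigma|^p\le(1+\Lambda r^\gamma)\int_B|P(\hg h)\sigma|^p,
\end{equation}
where $h$ minimizes the integral on the right in $u+HW_0^{1,p}(B)$. Then $\hg u$ is locally H\"older continuous in $\Omega$.
\end{lemma}

\begin{proof}
Let $g$ range in a compact subset of $\Omega$, and set $\Phi(r)=(\fint_{B_r(g)}|\hg u|^p)^{1/p}$ and $\gamma'=\gamma/\bar p$. By minimality, $\fint_B|\hg h|^p\le C\Phi(r)^p$. The second inequality in \eqref{mono}, the system for $h$, \eqref{almost} and \eqref{holder} give
\[
\Big(\fint_B|\hg u-\hg h|^p\Big)^{1/p}\le Cr^{\gamma'}\Phi(r).
\]
By Remark \ref{rem:basis}, for $0<\theta\le\frac12$ it follows that
\begin{gather}
\Phi(\theta r)\le C\big(1+\theta^{-Q}r^{\gamma'}\big)\Phi(r),\label{fr1}\\
\fint_{B_{\theta r}(g)}|\hg u-\hg h(g)|\le C\big(\theta^\alpha+\theta^{-Q}r^{\gamma'}\big)\Phi(r).\label{fr2}
\end{gather}

Given $s>0$, choose $\theta$ such that the constant in \eqref{fr1} satisfies $2C\le\theta^{-s}$. Then $\Phi(\theta r)\le\theta^{-s}\Phi(r)$ for all small $r$. By iteration, $\Phi(r)\le C_sr^{-s}$.

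Now use \eqref{fr2} with $\theta=r^{\gamma'/(2Q)}$, and take $s<\alpha\gamma'/(2Q)$. The right hand side is bounded by a positive power of $\theta r$, so Campanato's criterion applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:contact}]
The statement is local. By Darboux's theorem we may assume that $M$ is an open subset of $\He^n$ with its standard horizontal distribution. For $\R^N$-valued maps the energy is then $\int|(\hg u)\sigma(\cdot)|^p$, where $\sigma(\cdot)$ is a smooth field of invertible matrices which accounts for the metric and the volume. On $B_r(g)$ this integrand and the one frozen at $g$ agree up to a factor $1+O(r)$. So a local minimizer satisfies \eqref{almost} with $P=I$, $\sigma=\sigma(g)$ and $\gamma=1$, and Lemma \ref{lem:freeze} proves (1).

For (2), let $u$ be H\"older continuous with exponent $\gamma\le1$. After shrinking the domain, $u$ takes values in a compact subset of a coordinate chart of the target. In this chart the energy is $\int|P(u)(\hg u)\sigma(\cdot)|^p$, with $P(\cdot)$ smooth and invertible. Let $h$ be the minimizer on $B=B_r(g)$ of the energy frozen at $P=P(u(g))$ and $\sigma=\sigma(g)$, with the boundary values of $u$.

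The set $u(B)$ lies in the ellipsoid $\{y:|P(y-u(g))|\le Cr^\gamma\}$. The nearest point projection onto this ellipsoid, taken in the norm $|P\cdot|$, preserves the boundary values and does not increase the frozen energy. By uniqueness, $h$ takes values in the ellipsoid as well. For small $r$ the map $h$ is therefore an admissible competitor. Moreover, along both $u$ and $h$ the true and the frozen integrands agree up to a factor $1+O(r^\gamma)$. This gives \eqref{almost}, and Lemma \ref{lem:freeze} proves (2).

The last assertion is the Morrey embedding for $p>Q$, see \cite{Fol}.
\end{proof}

\end{document}
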